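# Complete collapse of white dwarfs: the Chandrasekhar mass is attained, and there is a mass gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Lin proved that the Chandrasekhar mass $M_{\rm Ch}$ is the infimum of the masses at which a radial white dwarf can shrink to a point in finite time. They left open whether the infimum is attained and whether every larger mass occurs. We show that the first answer is yes and the second is no. Smooth collapse occurs for every mass in $[M_{\rm Ch},M_{\rm GW})$, where $M_{\rm GW}$ is the largest Goldreich–Weber mass. Complete collapse is impossible for every mass in $(M_{\rm GW},8M_{\rm GW}]$. We also determine the possible energies, rates and limiting profiles.

## 1. Introduction

### 1.1 The problem

Let $r(t,x)$ be the radius enclosing mass $x\in[0,M]$. The radial Euler–Poisson system with the exact Chandrasekhar pressure is
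$$
r_{tt}+4\pi r^2P(\rho)_x+\frac{x}{r^2}=0,\qquad \rho=\frac1{4\pi r^2r_x},\qquad P(\rho)=\int_0^\rho\frac{4s^{2/3}\,ds}{3\sqrt{1+s^{2/3}}}. \tag{1.1}
$$

A *solution* is a function $r$ that is $C^2$ for $0<x<M$ and satisfies $r_x>0$ and (1.1) there. We require $r,r_t,r_{tt},\rho$ to extend continuously to $0\le x\le M$, with $r(t,0)=0$ and $\rho(t,M)=0$. Put $R(t)=r(t,M)$. A *complete collapse* is a solution on some interval $[-T,0)$ with $R(t)\to0$ as $t\uparrow0$.

A solution is *smooth* if:

- $r$ is $C^\infty$ for $0<x<M$;
- $r/x^{1/3}$ and $\rho$ are positive $C^\infty$ functions of $(t,x^{2/3})$ up to $x=0$;
- with $\xi=(M-x)^{1/5}$, both $(R-r)/\xi^2$ and $\rho/\xi^3$ are positive $C^\infty$ functions of $(t,\xi)$ up to $\xi=0$.

Smooth solutions have a physical vacuum and lie in the class of [CL, Definition 2.1] for every order. Every member of that class is a solution in our sense. So both our existence and our nonexistence results apply to the class of [CL].

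Integrals without a displayed variable, and the norm $\|\cdot\|$, refer to $L^2((0,M),dx)$. The energy is
$$
E=K+\int\Big(\frac{F(\rho)}\rho-\frac xr\Big),\qquad K=\tfrac12\|r_t\|^2,\qquad F(\rho)=4\int_0^\rho\sqrt{1+s^{2/3}}\,ds .
$$
It is conserved, since its flux $4\pi r^2r_tP$ vanishes at both ends. In the notation of [CL] it is $\mathscr E+4M$.

For $\gamma\ge0$ let $w=w_\gamma$ solve
$$
w''+\tfrac2zw'+\pi w^3=\tfrac34\gamma,\qquad w(0)=1,\quad w'(0)=0. \tag{1.2}
$$
Call $\gamma$ *admissible* if $w$ has a zero, and let $Z$ be the first one. Put $m(z)=4\pi\int_0^zw^3s^2ds$ and $M_\gamma=m(Z)$. Let $z_\gamma:[0,M_\gamma]\to[0,Z]$ be the inverse of $m$, and put $I_\gamma=\|z_\gamma\|^2$. The Lane–Emden case $\gamma=0$ is admissible, and $M_{\rm Ch}=M_0$. By Lemma 2.1 the admissible set is an interval $[0,\gamma_*]$, and
$$
M_{\rm Ch}<M_{\rm GW}:=\max_\gamma M_\gamma\le4\sqrt{2\pi}.
$$
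Set $M_\sharp=32\sqrt{2\pi}$, so that $M_\sharp\ge8M_{\rm GW}$. Numerically $M_{\rm GW}\approx1.045\,M_{\rm Ch}$ [GW] and $M_\sharp\approx17.6\,M_{\rm Ch}$. No numerical value is used in the proofs.

### 1.2 Previous results

For the homogeneous law $P=\rho^{4/3}$, the profiles (1.2) give exact homologous collapses [GW, Ma, FL]. For the law in (1.1), Cheng, Cheng and Lin [CCL] excluded complete collapse when $M<M_{\rm Ch}$.

The best existence result is that of Chen and Lin [CL]. They construct complete collapses of finite regularity, with $E\ge0$, for $M\in(M_{\rm Ch},M_{\rm Ch}+\varepsilon)$. Here $\varepsilon$ is unspecified and may depend on their energy parameter. They also describe the surface layer in detail. In [CL, §2.4] they leave open whether $M_{\rm Ch}$ itself, and whether every larger mass, admits complete collapse.

### 1.3 New results

**Theorem 1.** *Let $0<M\le M_\sharp$, $M\ne M_{\rm GW}$, and $E\in\mathbb R$. A complete collapse of mass $M$ and energy $E$ exists if and only if*
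$$
M_{\rm Ch}<M<M_{\rm GW},\qquad\text{or}\qquad M=M_{\rm Ch}\ \text{ and }\ E>0 .
$$
*In these cases a smooth one exists.*

We do not decide existence for $M=M_{\rm GW}$ or for $M>M_\sharp$. Theorem 1 follows from the continuity of $M_\gamma$ and the next two theorems.

**Theorem 2 (existence).** *Let $0\le\gamma<\gamma_*$ and $E\in\mathbb R$, with $E>0$ if $\gamma=0$. Let $\dot\lambda=-(2\gamma/\lambda+2E/I_\gamma)^{1/2}$ and $\lambda(0-)=0$. There is a smooth complete collapse of mass $M_\gamma$ and energy $E$ for which the three quotients*
$$
\frac{r}{\lambda z_\gamma},\qquad\frac{r_t}{\dot\lambda z_\gamma},\qquad\frac{\lambda^4P(\rho)}{w_\gamma(z_\gamma)^4}
$$
*equal $1+O(\lambda^{1/2})$, uniformly for $0<x<M_\gamma$.*

**Theorem 3 (arbitrary collapses).** *Consider any complete collapse. Limits are in $L^2(0,M)$ as $t\uparrow0$.*

1. *If $M=M_{\rm Ch}$, then $E>0$. Moreover $r/\lambda\to z_0$ and $r_t/\dot\lambda\to z_0$, where $\lambda=(2E/I_0)^{1/2}|t|$.*
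2. *If $M>M_{\rm Ch}$, then $R(t)\asymp|t|^{2/3}$.*
3. *If $M_{\rm Ch}<M\le M_\sharp$, there is $\gamma\in(0,\gamma_*]$ with $M=M_\gamma$ and $(9\gamma t^2/2)^{-1/3}r\to z_\gamma$.*

Thus the minimal-mass collapse has radius of order $|t|$, in contrast with the rate $|t|^{2/3}$ in [CL].

### 1.4 Tools and method

We use the following sharp inequality ([BCL, §3]; see also [CCL]). If $0\le\rho\in L^1\cap L^{4/3}(\mathbb R^3)$ has mass $M$, then
$$
\frac12\iint\frac{\rho(X)\rho(Y)}{|X-Y|}\,dX\,dY\le3\Big(\frac M{M_{\rm Ch}}\Big)^{2/3}\int\rho^{4/3}dX. \tag{1.3}
$$
For $M=M_{\rm Ch}$, equality holds only for translates and mass-preserving dilates of the Lane–Emden density. For radial densities the left side equals $\int x/r$, and $\int\rho^{4/3}dX=\int\rho^{1/3}$.

The proof of Theorem 3 adapts Sundman's analysis of total collision [Su] and Minty's monotonicity argument [Mi]. Its further ingredients are the multiplier inequality (3.5) and a lower bound on the mass of hollow profiles. Part 1 is an analogue of minimal-mass rigidity for the Schrödinger equation [Me].

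For Theorem 2 we build an approximate solution and correct it starting from the singular time, as in [RS, CL]. We take the pressure as the unknown in an integral equation, which avoids matched expansions. The correction uses time-differentiated energies, as in [CS, CL], applied directly to a finite element scheme. No local well-posedness theorem is needed.

## 2. The profiles

Put $\mu=\frac34\gamma$. Integrating (1.2) gives
$$
4w'=\gamma z-m/z^2,\qquad m'=4\pi z^2w^3. \tag{2.1}
$$
Every solution of (2.1) satisfies
$$
H'=-\tfrac2zw'^2,\qquad H=\tfrac12w'^2+\tfrac\pi4w^4-\mu w .
$$
In particular, the solutions of (1.2) are global.

**Lemma 2.1.** *The admissible set is an interval $[0,\gamma_*]$ with $0<\gamma_*<\infty$, and $w'(Z)<0$ for $\gamma<\gamma_*$. The mass $M_\gamma$ is continuous on $[0,\gamma_*]$ and analytic on $(0,\gamma_*)$. For $0<\gamma\le\gamma_*$ we have $M_{\rm Ch}<M_\gamma\le4\sqrt{2\pi}$.*

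*Proof.* Let $\gamma$ be admissible.

*Step 1: monotonicity.* Since $H(Z)\ge0$, we have $H\ge0$ on $[0,Z]$. At a critical point in $[0,Z)$ this gives $\pi w^3\ge4\mu$, hence $w''<0$. Therefore $4\mu\le\pi$ and $w'<0$ on $(0,Z)$.

The Pohozaev function $\mathcal P=z^3w'^2+z^2ww'+z^3(\frac\pi2w^4-2\mu w)$ satisfies $\mathcal P'=z^2w(\frac\pi2w^3-5\mu)$. This derivative can change sign only from positive to negative. As $\mathcal P(0)=0\le\mathcal P(Z)$, we get $\mathcal P\ge0$. Hence $\Theta=-zw'/w$ satisfies
$$
z\Theta'=\frac{\mathcal P+z^3(\frac\pi2w^4+\mu w)}{zw^2}\ge\frac\pi2z^2w^2. \tag{2.2}
$$

*Step 2: mass bounds.* Put $\vartheta=zw$, so that $z\vartheta'=(1-\Theta)\vartheta$. Then $\vartheta$ increases to a maximum $\vartheta_*$, attained where $\Theta=1$, and then decreases to zero. By (2.2), the function $(\Theta-1)^2+\frac\pi2\vartheta^2$ is nonincreasing before that point and nondecreasing after it. It equals $1$ at $z=0$. So $\vartheta_*^2\le2/\pi$ and $(\Theta-1)^2\ge\frac\pi2(\vartheta_*^2-\vartheta^2)$. Therefore
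$$
M_\gamma=4\pi\int_0^Z\vartheta^3\frac{dz}z\le8\pi\sqrt{\tfrac2\pi}\int_0^{\vartheta_*}\frac{\vartheta^2\,d\vartheta}{\sqrt{\vartheta_*^2-\vartheta^2}}\le4\sqrt{2\pi}.
$$
Integrating the first equation of (2.1) against $z\,dm$ gives
$$
\int\big(3w(z_\gamma)-x/z_\gamma\big)=-\gamma I_\gamma. \tag{2.3}
$$
By (1.3), $M_\gamma>M_{\rm Ch}$ when $\gamma>0$.

*Step 3: if $w'(Z)=0$, then $\partial_\mu w(Z)>0$.* We use a comparison argument of Kwong's type [K]. By (2.1), $\mu>0$. Let $\mathcal J=\partial_z^2+\frac2z\partial_z+3\pi w^2$ and $v_\beta=zw'+\beta w$. Then
$$
\mathcal Jw=2\pi w^3+\mu,\qquad\mathcal Jv_\beta=2\pi(\beta-1)w^3+(\beta+2)\mu,\qquad\mathcal J\partial_\mu w=1 .
$$
So $\phi=v_1-3\mu\,\partial_\mu w$ satisfies $\mathcal J\phi=0$, $\phi(0)=1$ and $\phi(Z)=-3\mu\,\partial_\mu w(Z)$. Green's formula gives $\int_0^Z\phi\,(\mathcal Jw)z^2dz=0$, so $\phi$ has a first zero $z_1<Z$.

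Suppose that $\phi$ has a second zero $z_2\le Z$. Choose $\beta<1$ with $\mathcal Jv_\beta(z_1)=0$. Since $\mathcal Jv_\beta$ is increasing,
$$
-z_i^2\phi'(z_i)v_\beta(z_i)=\int_0^{z_i}\phi\,(\mathcal Jv_\beta)z^2dz<0,\qquad i=1,2 .
$$
Thus $v_\beta(z_1)<0<v_\beta(z_2)$. This is impossible, because $v_\beta=w(\beta-\Theta)$, $\Theta$ increases, and $v_\beta(Z)=0$. Hence $\phi(Z)<0$.

*Step 4: the admissible set.* It is bounded by Step 1. It is closed because $\gamma Z^3\le M_\gamma\le4\sqrt{2\pi}$, by (2.1). A simple first zero, such as the one at $\gamma=0$, persists and depends analytically on $\gamma$.

A double first zero is a nondegenerate minimum, since $w''(Z)=\mu$. By Step 3, slightly smaller parameters are admissible and their first zeros tend to $Z$. Slightly larger parameters give a positive local minimum before any zero, so they are not admissible, by Step 1.

The admissible set is therefore compact and contains a left neighbourhood of each of its positive points. So it is an interval $[0,\gamma_*]$, a double zero occurs only at $\gamma_*$, and $M_\gamma$ has the stated regularity. ∎

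**Lemma 2.2 (hollow profiles are heavy).** *Let $\gamma>0$ and $0<z_1<z_2$. Suppose that $(w,m)$ solves (2.1) on $[z_1,z_2]$, with $w>0$ inside, $w(z_1)=w(z_2)=0$ and $m(z_1)\ge0$. Then $m(z_2)>M_\sharp$.*

*Proof.* By (2.1), $0\le w'(z_1)\le\mu z_1/3$. Since $H\ge H(z_2)\ge0$, we have $w'^2\ge2\mu w-\frac\pi2w^4$ and $\max w\ge w_*:=(4\mu/\pi)^{1/3}$. Hence
$$
\frac{\mu^2z_1^2}{18}\ge H(z_1)\ge\frac2{z_2}\int_{z_1}^{z_2}w'^2dz\ge\frac4{z_2}\int_0^{w_*}\sqrt{2\mu w-\tfrac\pi2w^4}\,dw=\frac{4\sqrt{2\pi}\,\mu}{3z_2}.
$$
So $\mu z_2^3>24\sqrt{2\pi}$. Finally $w'(z_2)\le0$ gives $m(z_2)\ge\frac43\mu z_2^3>32\sqrt{2\pi}$. ∎

## 3. Proof of Theorem 3

From now on $\tau=-t$. Primes on functions of time denote $\tau$-derivatives.

### 3.1 Preliminaries

Put
$$
I=\|r\|^2,\qquad\ell=\sqrt I,\qquad N[r]=\int\rho^{1/3},\qquad U[r]=3N[r]-\int\frac xr .
$$
Both $N$ and $U$ are homogeneous of degree $-1$ in $r$. Since $F>3\rho^{4/3}$, we have $K+U<E$.

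Multiplying (1.1) by $r$ gives $I''=2K+2E-2\int(F-3P)/\rho$. Here
$$
0\le F-3P=4\int_0^\rho(1+s^{2/3})^{-1/2}ds\le6\rho^{2/3}.
$$
Hölder's inequality gives
$$
\int\rho^{2/3}dX\le\Big(\int(\ell^2+|X|^2)\rho\,dX\Big)^{2/3}\Big(\int\frac{dX}{(\ell^2+|X|^2)^2}\Big)^{1/3}\le C\ell .
$$
Consequently
$$
I''=2K+2E+O(\ell). \tag{3.1}
$$

Let $0<x_0\le M$ with $x_0<M_{\rm Ch}$. Hölder's inequality, and (1.3) applied to the inner mass $x_0$, give
$$
r(x)\ge\frac{c\,x^{4/3}}{N[r]},\qquad U[r]\ge3\Big(1-\Big(\frac{x_0}{M_{\rm Ch}}\Big)^{2/3}\Big)N[r]-\frac{M(M-x_0)}{r(x_0)}. \tag{3.2}
$$
Taking $x_0=M$ recovers the result of [CCL] that complete collapse requires $M\ge M_{\rm Ch}$.

### 3.2 The critical mass

Let $M=M_{\rm Ch}$. Then $U\ge0$, so $E>0$ and $\ell'^2\le2K\le2E$. Hence $I'\to0$ as $\tau\downarrow0$, and (3.1) gives $\ell'>0$ for small $\tau$. Therefore
$$
(\ell\ell'^2)'=\ell'(I''-\ell'^2)\ge\ell'(2E-C\ell).
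$$
Integration from zero yields $\ell'^2\ge2E-C\ell$. Thus $\ell\sim\sqrt{2E}\,\tau$, and $\zeta=r/\ell$ satisfies
$$
\ell^2\|\zeta_\tau\|^2=\|r_\tau-\ell'\zeta\|^2=2K-\ell'^2\le C\tau .
$$
So $\|\zeta_\tau\|$ is integrable at zero. It follows that $\zeta\to\bar\zeta$ and $r_\tau\to\sqrt{2E}\,\bar\zeta$ in $L^2$, with $\|\bar\zeta\|=1$.

The function $\bar\zeta$ is nondecreasing, and $\zeta\to\bar\zeta$ at its continuity points. Choose such a point $x_0<M$ with $\bar\zeta(x_0)>0$. Since $U[\zeta]\le\ell E\to0$, (3.2) bounds $N[\zeta]$ and gives $x/\zeta\le Cx^{-1/3}$.

So $\int x/\zeta\to\int x/\bar\zeta$. The densities of $\zeta$ converge weakly in $L^{4/3}(\mathbb R^3)$ to the radial density of mass $M_{\rm Ch}$ with radius function $\bar\zeta$. By lower semicontinuity, this density gives equality in (1.3). Hence $\bar\zeta=z_0/\sqrt{I_0}$, which proves part 1.

### 3.3 The supercritical rate

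Let $M>M_{\rm Ch}$. By (1.1), $P(\rho)_x$ is continuous up to $x=M$. It is nonpositive there, because $P\ge0$ vanishes at $M$. Thus $R''\ge-M/R^2$, and $\frac12R'^2-M/R$ is nondecreasing wherever $R'>0$. Following such an interval to its right endpoint, which is $T$ or a zero of $R'$, gives $R'\le CR^{-1/2}$. Hence $R\le C\tau^{2/3}$.

Now put $s=\log\tau$, $\zeta=\tau^{-2/3}r$ and $J=\|\zeta\|^2$. The function $\zeta$ is bounded, and (3.1) becomes
$$
J_{ss}+J_s=\|\zeta_s\|^2+O(e^{2s/3}). \tag{3.3}
$$
Since $J$ is bounded, $J_s$ is bounded along some sequence tending to $-\infty$. Integrating (3.3) gives
$$
\int_{-\infty}^{\log T}\|\zeta_s\|^2ds<\infty. \tag{3.4}
$$
So $J_s+J$ has a limit $J_\infty$ at $-\infty$. Being bounded, $J$ has the same limit. We claim that $J_\infty>0$.

Let $r_0(x)$ be a bounded $C^1$ radius function on $(0,M)$ with $\partial_xr_0>0$, $\inf r_0>0$ and bounded density $\rho_0$. With $\eta=r/r_0$,
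$$
4\pi P\,\partial_x\Big(\frac{r^4}{r_0}\Big)=\frac{4P}\rho\,\eta-\frac P{\rho_0}\,\eta^4\le\frac{3P}{\rho^{4/3}}\,\rho_0^{1/3}\le3\rho_0^{1/3}.
$$
Here we maximized over $\eta$ and used $P\le\rho^{4/3}$. Multiplying (1.1) by $r^2/r_0$ and integrating by parts gives
$$
\int\frac{r^2r_{\tau\tau}}{r_0}\le U[r_0]. \tag{3.5}
$$

By (2.3), the radius $z_0(xM_{\rm Ch}/M)$ has $U<0$. So does $r_0=z_0(xM_{\rm Ch}/M)+\varepsilon$ for small $\varepsilon>0$. The positive function $Y=\int r^3/(3r_0)$ is $O(\tau^2)$ and satisfies
$$
Y''\le U[r_0]+CRK\le U[r_0]+C(J+\|\zeta_s\|^2).
$$
Also $Y'\to0$ along some sequence $\tau\downarrow0$. If $J_\infty=0$, integration and (3.4) give $Y'\le U[r_0]\tau+o(\tau)<0$ for small $\tau$. This contradicts $Y>0=Y(0+)$. Hence $J_\infty>0$. Since $I\le MR^2$, part 2 follows.

### 3.4 The limiting equation

Put $V=\frac{4\pi}3\zeta^3$ and $p=\tau^{8/3}P(\rho)=\tau^{8/3}P(\tau^{-2}/V_x)$. Equation (1.1) reads
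$$
-p_x=\partial_s\Big(\frac{\zeta_s}{4\pi\zeta^2}\Big)+\frac1{4\pi}\Big(\frac x{\zeta^4}-\frac2{9\zeta}+\frac{\zeta_s}{3\zeta^2}+\frac{2\zeta_s^2}{\zeta^3}\Big). \tag{3.6}
$$
For each constant $k>0$, monotonicity of $P$ gives
$$
(p-p_k)(V_x-k)\le0,\qquad p_k:=\tau^{8/3}P(\tau^{-2}/k)\longrightarrow k^{-4/3}. \tag{3.7}
$$

By Helly's theorem, the trajectory $\zeta(s)$ is precompact in $L^2$. Let $\zeta(s_n)\to\bar\zeta$ with $s_n\to-\infty$. By (3.4), the convergence is uniform for $s\in[s_n,s_n+1]$, and $\zeta_s\to0$ in $L^2$ on these strips.

Let $m_0=\inf\{x:\bar\zeta(x)>0\}$. Since $J_\infty>0$, we have $m_0<M$. By monotonicity in $x$, for each $x_0>m_0$ the function $\zeta$ is bounded away from zero on $[s_n,s_n+1]\times[x_0,M]$, uniformly for large $n$. For $x>m_0$ put
$$
\bar V=\frac{4\pi}3\bar\zeta^3,\qquad G=\frac1{4\pi}\Big(\frac x{\bar\zeta^4}-\frac2{9\bar\zeta}\Big),\qquad\bar p(x)=\int_x^MG .
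$$
Fix $0\le\varphi\in C_c^\infty(0,1)$ of integral one, and write $\langle f\rangle_n=\iint\varphi(s-s_n)f\,dx\,ds$.

Suppose that a $C^1$ function $\Phi(s,x)$ has the following properties on the strips, uniformly for large $n$:

- $\Phi$ is bounded and $\Phi_s$ is bounded in $L^2$;
- $\zeta$ is bounded away from zero on the support of $\Phi$;
- $\Phi(s_n+\cdot,\cdot)$ converges in measure to a function $\bar\Phi(x)$.

Multiplying (3.6) by $\varphi(s-s_n)\Phi$ and integrating by parts in $x$ and $s$ gives
$$
\langle p\,\Phi_x\rangle_n\longrightarrow\int_{m_0}^M\bar\Phi\,G . \tag{3.8}
$$

*The pressure law in the limit.* For $0\le\alpha\in C_c^\infty(m_0,M)$, apply (3.8) to $\Phi=\int_0^x\alpha$ and to $\Phi=\int_0^x\alpha V_x=\alpha V-\int_0^x\alpha'V$. By Fubini's theorem,
$$
\langle\alpha p\rangle_n\to\int\alpha\bar p\,dx,\qquad\langle\alpha pV_x\rangle_n\to\int\alpha\bar p\,d\bar V .
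$$
Also $\langle\alpha V_x\rangle_n\to\int\alpha\,d\bar V$. So $\bar p\ge0$, and (3.7) gives the inequality of measures
$$
(\bar p-k^{-4/3})(d\bar V-k\,dx)\le0\quad\text{on }(m_0,M),\qquad\text{for every }k>0 .
$$
The function $\bar p$ is continuous and the measure $d\bar V$ is finite. Varying $k$, we conclude that
$$
\{\bar p=0\}\text{ is Lebesgue null},\qquad d\bar V=\bar p^{-3/4}dx\ \text{ on }\{\bar p>0\}. \tag{3.9}
$$

*If $\bar V(m_0+)>0$, then $\bar p(m_0+)=0$.* Let $\psi$ increase smoothly from $0$ to $1$, with $\psi'$ compactly supported in $(0,\bar V(m_0+))$. Taking $\Phi=\psi(V)$ gives
$$
\langle\psi'(V)pV_x\rangle_n\to\bar p(m_0+).
$$
Since this holds for every such $\psi$, the sequence $\langle|\psi''(V)|pV_x\rangle_n$ is bounded. By monotonicity in $x$, we have $x-m_0\to0$ uniformly on the parts of the strips where $V\in\operatorname{supp}\psi'$. So the choice $\Phi=(x-m_0)\psi'(V)$, for which $\bar\Phi=0$, gives $\langle\psi'(V)p\rangle_n\to0$.

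By (3.7), $pV_x\le kp+p_kV_x$. Moreover $\langle\psi'(V)V_x\rangle_n\le1$. Hence $\bar p(m_0+)\le k^{-4/3}$ for every $k$, as claimed.

### 3.5 Identification of the limit

Assume $M\le M_\sharp$. Let $(x_1,x_2)$ be a component of $\{\bar p>0\}$. By (3.9), $\bar\zeta$ maps it diffeomorphically onto an interval $(z_1,z_2)$. Let $m$ be the inverse map and put $w=\bar p(m)^{1/4}$. Then (3.9) and $\bar p_x=-G$ say exactly that $(w,m)$ solves (2.1) with parameter $2/9$. Also $w(z_2)=0$.

If $z_1>0$, then $w(z_1)=0$. This follows by continuity when $x_1>m_0$, and from the last claim of §3.4 when $x_1=m_0$. Lemma 2.2 then gives $M>M_\sharp$, a contradiction. So $z_1=0$ and $x_1=m_0$. There is thus only one component, and $x_2=M$ by (3.9).

If $m_0>0$, then (2.1) gives $w\ge c/z$ near zero, and $m'$ is not integrable. So $m_0=0$.

Now $U[\zeta]\le\tau^{2/3}E$, so (3.2) with $x_0=M_{\rm Ch}/2$ bounds $N[\zeta(s_n)]$. It follows that $m(z)\le Cz^{3/4}$. Using (2.1) repeatedly, we get $w=O(z^{-1/4})$, then $m=O(z^{9/4})$, then $w'=O(z^{1/4})$. Thus $w$ is regular at the centre. Moreover $w(0)>0$, since $H(0)>H(z_2)\ge0$.

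By scaling, $\gamma=\frac29w(0)^{-3}$ is admissible, $M=M_\gamma$, and $\bar\zeta=(9\gamma/2)^{1/3}z_\gamma$.

By Lemma 2.1, at most countably many $\gamma$ have $M_\gamma=M$. The set of limit points of the continuous precompact trajectory $\zeta(s)$ is connected. Being countable, it is a single point. This proves part 3. ∎

## 4. An approximate solution of infinite order

Fix $\gamma$ and $E$ as in Theorem 2, and put $M=M_\gamma$. Regard $z=z_\gamma(x)$ and $w=w_\gamma(z)$ as functions of $x$. Put
$$
y=M-x,\qquad\kappa=\frac x{z^3}-\gamma=-\frac{4w'}z,\qquad\sigma=\frac{2E}{I_\gamma},\qquad b=2\gamma+\sigma\lambda,\qquad D=\lambda\partial_\lambda .
$$
The function $\kappa$ is bounded, $x\asymp z^3$, and $y\asymp w^4\asymp(Z-z)^4$. We work with small $\lambda$, so $b>0$. Since $\lambda_\tau^2=b/\lambda$,
$$
\partial_\tau^2(\lambda f)=\lambda^{-2}\mathcal If,\qquad\mathcal I=(bD-\gamma)(D+1).
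$$
Also $\tau\partial_\tau$ is $D$ times a positive function of $\lambda$ that is smooth up to $\lambda=0$, and
$$
\tau^{-2}\asymp(\gamma+\lambda)\lambda^{-3},\qquad c\lambda^{3/2}\le\tau\le C\lambda. \tag{4.1}
$$

From now on $V=\frac{4\pi}3r^3$, so that $V_x=1/\rho$. We solve (1.1) in the integrated form
$$
P(\rho)=\int_x^MB[V],\qquad B[V]=\frac{r_{\tau\tau}}{4\pi r^2}+\frac x{4\pi r^4}. \tag{4.2}
$$

### 4.1 The pressure law

Define functions $g,h$ of the pressure by
$$
\rho^{-1}=P^{-3/4}g(P),\qquad\rho^2P'(\rho)=\tfrac43P^{7/4}h(P).
$$
For $k\ge1$ they satisfy
$$
\begin{gathered}
g\asymp\min(1,P^{3/20}),\qquad1-1/h\ge c(1+P)^{-1/2},\\
|1-g|+|(P\partial_P)^k\log g|+|(P\partial_P)^k\log h|\le C_k(1+P)^{-1/2}.
\end{gathered} \tag{4.3}
$$
To see this, put $\nu=(1+\rho^{-2/3})^{-1/2}$ and $\Xi=P/\rho^{4/3}=\frac43\int_0^1s^{1/3}\nu(s\rho)\,ds$. We have $\rho\nu_\rho=\nu/(3+3\rho^{2/3})$ and $s^{1/3}\nu(\rho)\le\nu(s\rho)\le\nu(\rho)$. Hence $\frac45\nu\le\Xi\le\nu$, $\Xi(\infty)=1$, and
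$$
|(\rho\partial_\rho)^k\nu|+|(\rho\partial_\rho)^k\Xi|\le C_k\nu/(1+\rho^{2/3}).
$$
Now (4.3) follows from $g=\Xi^{3/4}$, $h=\nu\Xi^{-7/4}\ge\nu^{-3/4}$, $P\partial_P=\frac{3\Xi}{4\nu}\rho\partial_\rho$ and $1+\rho^{2/3}\asymp(1+P)^{1/2}$.

### 4.2 The ansatz

The unknown is a pair $X=(a(\lambda),\varpi(\lambda,z))$. Set $\Lambda=\lambda e^a$ and prescribe the pressure
$$
\bar P=\Lambda^{-4}w^4e^{\varpi}.
$$
Introduce the operators
$$
\mathcal Af=\frac3{z^3}\int_0^zf\,s^2ds,\qquad\mathcal Bf=\frac1{w^4}\int_z^Zf\,w^3s\,ds .
$$
They satisfy $\mathcal A1=\mathcal B\kappa=1$. The pressure $\bar P$ determines a density $\bar\rho$, a volume $\bar V=\int_0^x\bar\rho^{-1}$, and a radius $\Lambda ze^u$, where
$$
e^{3u}=\mathcal A\big[e^{-3\varpi/4}g(\bar P)\big]. \tag{4.4}
$$
Since $dx=4\pi w^3z^2dz$, the error in (4.2) is
$$
\mathfrak r:=\bar P-\int_x^MB[\bar V]=\Lambda^{-4}w^4\,\mathcal R(X),
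$$
where
$$
\mathcal R(X)=e^\varpi-\mathcal B\big[(\kappa+\gamma)e^{-4u}+e^{2a-2u}\mathcal Ie^{a+u}\big]. \tag{4.5}
$$

Let $O^\alpha$ be the class of functions of small $\lambda>0$ and $z\in(0,Z)$ such that every $D^if$ is continuous and bounded by $C_i\lambda^\alpha$. No $z$-derivatives are required. Put
$$
S^\alpha=(w+\lambda)^{-1/2}O^\alpha,\qquad\epsilon=\frac\lambda{w+\lambda}.
$$
The operator $D$ commutes with $\mathcal A$ and $\mathcal B$. Since $w\asymp Z-z$, direct integration gives $\mathcal A\epsilon^2\le C\lambda\epsilon$ and
$$
O^\alpha\subset S^\alpha\subset O^{\alpha-1/2},\qquad\mathcal AS^\alpha\subset O^\alpha,\qquad\mathcal A(\epsilon^2O^\alpha)\subset S^{\alpha+3/2},\qquad\mathcal BS^\alpha\subset S^\alpha. \tag{4.6}
$$

Let $\mathcal X^\alpha$ consist of the pairs with $\varpi\in S^\alpha$ and $ba\in O^\alpha$. When $\gamma=0$ this allows the dilation $a$ to lie only in $O^{\alpha-1}$. Define
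$$
\mathcal T=\begin{cases}\gamma(2D+3)(D-1),&\gamma>0,\\ \sigma\lambda D(D+1),&\gamma=0.\end{cases}
$$
For $\tilde X=(\tilde a,\tilde\varpi)$ put
$$
\tilde u=-\tfrac14\mathcal A\tilde\varpi,\qquad\mathcal L\tilde X=\tilde\varpi+\mathcal B\big[4\kappa\tilde u-\mathcal T(\tilde a+\tilde u)\big].
$$
Then $\mathcal L$ maps $\mathcal X^\alpha$ into $S^\alpha$.

**Lemma 4.1.** *We have $\mathcal R(0)\in S^{3/2}$. If $X\in\mathcal X^{3/2}$, then $u\in S^{3/2}$. If also $\tilde X\in\mathcal X^\alpha$ with $\alpha\ge\frac32$, then*
$$
\mathcal R(X+\tilde X)-\mathcal R(X)-\mathcal L\tilde X\in S^{\alpha+1/2}.
$$

*Proof.* We have $a\in O^{1/2}$ and $\varpi\in O^1$, so $(1+\bar P)^{-1/2}\asymp\epsilon^2$. By (4.3), both $g(\bar P)-1$ and $\bar Pg'(\bar P)$ lie in $\epsilon^2O^0$. Thus (4.4) and (4.6) give $u\in S^{3/2}\subset O^1$. Since $\mathcal I1=-\gamma$ and $\mathcal B\kappa=1$, it follows that $\mathcal R(0)\in S^{3/2}$.

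These bounds hold uniformly along the segment from $X$ to $X+\tilde X$. Let $\delta$ denote differentiation along it. From (4.4),
$$
3e^{3u}\delta u\in\mathcal A\big[-\tfrac34\tilde\varpi+S^{\alpha+1}+\epsilon^2O^{\alpha-1}\big],
$$
so $\delta u-\tilde u\in S^{\alpha+1/2}$. Next,
$$
\delta\mathcal R=e^\varpi\tilde\varpi-\mathcal B\Big[-4(\kappa+\gamma)e^{-4u}\delta u+2(\tilde a-\delta u)e^{2a-2u}\mathcal Ie^{a+u}+e^{2a-2u}\mathcal I\big(e^{a+u}(\tilde a+\delta u)\big)\Big].
$$
All exponentials lie in $1+O^{1/2}$. The coefficients of $\mathcal I$ lie in $bO^0$, so $\tilde a$ always carries a factor $b$. Modulo $S^{\alpha+1/2}$ we obtain
$$
\delta\mathcal R\equiv\tilde\varpi+\mathcal B\big[4\kappa\tilde u-(\mathcal I-2\gamma)(\tilde a+\tilde u)\big].
$$
If $\gamma=0$, then $\mathcal I=\mathcal T$. If $\gamma>0$, then $\mathcal I-2\gamma-\mathcal T=\sigma\lambda D(D+1)$, which contributes only $S^{\alpha+1}$. Integration along the segment finishes the proof. ∎

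**Lemma 4.2.** *For $f\in S^\alpha$ with $\alpha\ge\frac32$, there is $\tilde X\in\mathcal X^\alpha$ with $\mathcal L\tilde X-f\in S^{\alpha+1}$.*

*Proof.* Let $Lv=-\frac43w^{-3}z^{-4}(w^4z^4v_z)_z$. If $v$, $v_z$ and $Lv$ are bounded, then
$$
-4\big(v+\tfrac13zv_z\big)+4\mathcal B(\kappa v)=-\mathcal BLv .
$$
Indeed, after multiplication by $w^4$ both sides vanish at $Z$ and have derivative $w^3zLv$.

Take $\tilde\varpi=f-4(v+\frac13zv_z)$. Then $\tilde u=v-\frac14\mathcal Af$, and
$$
\mathcal L\tilde X=f+\mathcal B\big[f_1-Lv-\mathcal T(\tilde a+v)\big],\qquad f_1=\tfrac14\mathcal T\mathcal Af-\kappa\mathcal Af\in O^\alpha .
$$
We shall find $v$ with $v,v_z\in O^\alpha$. The equation $Lv=f_2$ with natural boundary conditions means
$$
\tfrac43w^4z^4v_z=-\int_0^zf_2\,w^3s^4ds=\int_z^Zf_2\,w^3s^4ds. \tag{4.7}
$$

*The case $\gamma=0$.* Let $\bar f_1(\lambda)$ be the mean of $f_1$ for the weight $w^3z^4dz$. Since $\alpha>1$, two integrations from $\lambda=0$ solve $\mathcal T\tilde a=\bar f_1$ with $\tilde a\in O^{\alpha-1}$. Define $v$ by (4.7), with $f_2=f_1-\bar f_1$ and $v|_{z=0}=0$. Then $v,v_z\in O^\alpha$. The remaining error is $-\mathcal B\mathcal Tv\in S^{\alpha+1}$.

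*The case $\gamma>0$.* Take $\tilde a=0$. Realize $L$ as the nonnegative self-adjoint operator on $\mathcal H=L^2(w^3z^4dz)$ given by the form $\frac43\int w^4z^4v_z^2\,dz$ on its maximal domain. Elements of its domain satisfy (4.7). Since $\mathcal T=2\gamma((D+\frac14)^2-\frac{25}{16})$, a solution of $(L+\mathcal T)v=f_1$ is
$$
v(\lambda)=\frac1{2\gamma}\int_0^\infty e^{-s/4}\,\frac{\sin(s\Omega)}\Omega\,f_1(\lambda e^{-s})\,ds,\qquad\Omega^2=\frac L{2\gamma}-\frac{25}{16}.
$$
The kernel has operator norm at most $se^s$, and $\alpha>1$. So $\|D^iv\|_{\mathcal H}\le C_i\lambda^\alpha$ for all $i$.

Apply $D^i$ to (4.7), with $f_2=f_1-\mathcal Tv$. Cauchy–Schwarz gives $|D^iv_z|\le C_i\lambda^\alpha z^{-3/2}w^{-2}$, hence $|D^iv|\le C_i\lambda^\alpha z^{-1/2}w^{-1}$. Three further substitutions into (4.7), each for all $i$, bound $\lambda^{-\alpha}|D^iv_z|$ successively by $C_iw^{-1}$, $C_iw^{-1/2}$ and $C_i$. Thus $v,v_z\in O^\alpha$. ∎

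**Proposition 4.3.** *There is $X\in\mathcal X^{3/2}$ with $\mathcal R(X)\in S^\alpha$ for every $\alpha$.*

*Proof.* The two lemmas give inductively $X_k\in\mathcal X^{(3+k)/2}$, $k\ge0$, with $\mathcal R(\sum_{j<k}X_j)\in S^{(3+k)/2}$. Take a Borel sum $X=\sum_k\chi_0(\lambda/\lambda_k)X_k$, where $\chi_0$ is a smooth cutoff equal to one near zero. Choose $\lambda_k$ so small that the first $k$ seminorms of the $k$-th term in $\mathcal X^{(2+k)/2}$ are at most $2^{-k}$. Then $X-\sum_{j<k}X_j\in\mathcal X^{(3+k)/2}$ for every $k$, and Lemma 4.1 applies. ∎

## 5. Proof of Theorem 2

Fix $X$ from Proposition 4.3 and put $\bar v=\bar V_x=1/\bar\rho$. A quantity is *flat* if it is $O(\tau^N)$ for every $N$, uniformly in $x$ and in the discretization parameter below. We write $\flat$ for any flat quantity.

For a volume function $V$ put $\mathfrak m=(4\pi r^2)^{-2}$ and $\mathfrak a=\rho^2P'(\rho)$. Then $-\mathfrak a$ is the derivative of the pressure with respect to $V_x$, and
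$$
B[V]=\mathfrak m\Big(V_{\tau\tau}-\frac{2V_\tau^2}{3V}+4\pi x\Big). \tag{5.1}
$$
Bars denote values at $\bar V$. Section 4 gives, for every $i$,
$$
|\partial_\tau^i\bar v|\le C_i\tau^{-i}\bar v,\qquad|\partial_\tau^i\mathfrak r|\le\flat\,y,\qquad\bar V\asymp\lambda^3x. \tag{5.2}
$$
Up to factors bounded above and below by powers of $\tau$, the functions $\bar v$, $\bar{\mathfrak a}$, $\bar{\mathfrak m}$ equal $y^{-3/5}$, $y^{8/5}$, $x^{-4/3}$, respectively.

### 5.1 The finite element scheme

Divide $[0,M]$ into $n$ equal cells. Let $\mathbb V_n$ consist of the continuous functions $\varphi$ with $\varphi(0)=0$ and $y^{3/5}\varphi_x$ constant on each cell. Let $\chi$ be smooth, zero on $[0,1]$ and one on $[2,\infty)$. We seek $V=\bar V+\psi$, with $\psi(\tau)\in\mathbb V_n$, such that
$$
\int(\beta\varphi+q\varphi_x)=0\qquad\text{for all }\varphi\in\mathbb V_n, \tag{5.3}
$$
where
$$
\beta=B[V]-B[\bar V],\qquad q=\bar P-P(\rho)-\chi(n\tau)\mathfrak r .
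$$
While $\sup|\psi_x|/\bar v<1$, this is a smooth second-order system of ordinary differential equations with positive definite mass matrix. We take the solution that vanishes for $\tau\le1/n$.

A subscript $j$ on $\psi$, $\beta$ or $q$ denotes $\partial_\tau^j$. Put
$$
\Sigma_k=\max_{i\le k}\ \tau^i\sup_x\frac{|\partial_x\psi_i|}{\bar v}.
$$
Integration in $x$ gives $\tau^i|\psi_i|\le\Sigma_k\bar V$ for $i\le k$.

**Proposition 5.1.** *There is $T_0\in(0,\frac12]$ with the following property. Let $k\ge6$, and suppose that $\Sigma_6\le\tau$ and $\Sigma_k\le C_*$ on $(0,T']$, where $T'\le T_0$. Then $\Sigma_{2k-5}$ is flat on $(0,T']$, with constants independent of $n$ and $T'$.*

*Proof.* Since $\Sigma_0\le\frac12$, we have $\mathfrak a\asymp\bar{\mathfrak a}$ and $\mathfrak m\asymp\bar{\mathfrak m}$. We use Gronwall's inequality in the following form. If $\mathcal E\ge0$ vanishes near $\tau=0$ and $\mathcal E'\le C\mathcal E/\tau+\flat$, then $\mathcal E$ is flat.

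*Step 1: the lowest energy.* Put
$$
\mathfrak a_0=\tfrac43w^7,\qquad\mathfrak b_0=\frac\kappa{4\pi^2z^4},\qquad V_0=\tfrac{4\pi}3z^3 .
$$
Then $\partial_xV_0=w^{-3}$ and $-(\mathfrak a_0\partial_xV_0)_x=\mathfrak b_0V_0$. For $\psi\in\mathbb V_n$ it follows that
$$
\int(\mathfrak a_0\psi_x^2-\mathfrak b_0\psi^2)=\int\mathfrak a_0V_0^2\big((\psi/V_0)_x\big)^2\ge0 .
$$
The boundary term $\frac43w^4\psi^2/V_0$ vanishes at both ends. Define
$$
Q=\int(\bar{\mathfrak a}\psi_x^2-\Lambda^{-7}\mathfrak b_0\psi^2).
$$
We have $\Lambda^7\bar{\mathfrak a}=\mathfrak a_0e^{7\varpi/4}h(\bar P)$ with $\varpi\in O^1$. So (4.3) gives
$$
\Lambda^{-7}\mathfrak a_0\le(1-c\epsilon^2+C\lambda)\bar{\mathfrak a},\qquad|\tau\partial_\tau\log(\Lambda^7\bar{\mathfrak a})|\le C(\epsilon^2+\lambda). \tag{5.4}
$$
Since $\Lambda^{-7}z^{-4}\asymp\lambda^{-3}\mathfrak m$, we have the two lower bounds
$$
Q\ge\int(c\epsilon^2-C\lambda)\bar{\mathfrak a}\psi_x^2,\qquad Q\ge\int\bar{\mathfrak a}\psi_x^2-C\lambda^{-3}\int\mathfrak m\psi^2 .
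$$
Take their convex combination, with a large multiple of $\lambda$ as the weight of the second, and use $\tau\le C\lambda$. For large $C_1$ and small $T_0$,
$$
\mathcal E_0:=Q+\int\mathfrak m\Big(\psi_1^2+\frac{C_1}{\tau^2}\psi^2\Big)\ge\int\mathfrak m\Big(\psi_1^2+\frac{\psi^2}{\tau^2}\Big)+c\int(\epsilon^2+\lambda)\bar{\mathfrak a}\psi_x^2. \tag{5.5}
$$
By (5.4), the derivative of $Q$ at fixed $\psi$ is
$$
-7\frac{\Lambda_\tau}\Lambda Q+O(\tau^{-1})\int(\epsilon^2+\lambda)\bar{\mathfrak a}\psi_x^2=O(\mathcal E_0/\tau).
$$

Since $u$ and $\Sigma_0$ are $O(\lambda)$, the gravitational part of $\beta$ is
$$
4\pi x(\mathfrak m-\bar{\mathfrak m})=-\Lambda^{-7}\frac{\kappa+\gamma}{4\pi^2z^4}\,\psi\,(1+O(\lambda)).
$$
Using (4.1), (5.1) and Taylor's formula, we obtain
$$
\beta=\mathfrak m\psi_2-\Lambda^{-7}\mathfrak b_0\psi+O\Big(\mathfrak m\frac{|\psi_1|}\tau+\mathfrak m\frac{|\psi|}{\tau^2}\Big),\qquad q=\bar{\mathfrak a}\psi_x+O\Big(\frac{\bar{\mathfrak a}\psi_x^2}{\bar v}\Big)+\flat\,y .
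$$
Test (5.3) with $\psi_1$. Since $|\partial_x\psi_1|\le\bar v$, the two error terms in $q$ contribute at most
$$
C\int\bar{\mathfrak a}\psi_x^2+\flat\le C\mathcal E_0/\lambda+\flat .
$$
Therefore $\mathcal E_0'\le C\mathcal E_0/\tau+\flat$. So $\mathcal E_0$ is flat. By (5.5), the norms $\|\sqrt{\mathfrak m}\,\psi\|$, $\|\sqrt{\mathfrak m}\,\psi_1\|$ and $\|\sqrt{\mathfrak a}\,\psi_x\|$ are flat.

*Step 2: the differentiated equation.* We claim that
$$
|q_j-\mathfrak a\,\partial_x\psi_j|\le C\mathfrak a\sum_{i<j}\tau^{i-j}|\partial_x\psi_i|+\flat\,y\qquad(1\le j\le2k), \tag{5.6}
$$
$$
|\beta_j-\mathfrak m\psi_{j+2}|\le C\mathfrak m\Big(\frac{|\psi_{j+1}|}\tau+\sum_{i\le j}\tau^{i-j-3}|\psi_i|\Big)\qquad(0\le j\le2k-1). \tag{5.7}
$$

Write $\Pi(v)=-P(1/v)$. By §4.1, $|v^{l-1}\Pi^{(l)}(v)|\le C_l\Pi'(v)$ for $l\ge1$. The derivative $\partial_\tau^j\Pi(V_x)$ is a sum of terms
$$
\Pi^{(l)}(V_x)\prod_{p=1}^l\partial_\tau^{i_p}(\bar v+\psi_x),\qquad i_p\ge1,\quad i_1+\dots+i_l=j .
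$$
Expand the products. A term with no factor $\partial_x\psi_i$ differs from its value at $\psi=0$ by $O(\mathfrak a\tau^{-j}|\psi_x|)$. In any other term, keep one factor $\partial_x\psi_i$ of highest index. The remaining such factors have index at most $k$, so they are controlled by $\Sigma_k$. The only term with $i=j$ is $\mathfrak a\,\partial_x\psi_j$. This proves (5.6).

The same expansion applies to (5.1), where $\mathfrak m$ is a constant multiple of $V^{-4/3}$. The total number of derivatives is at most $j+2\le2k+1$, so the second highest index is again at most $k$. For the gravitational term use $x/\bar V\le C\tau^{-3}$. This proves (5.7).

*Step 3: higher energies.* For $1\le j\le2k-1$ put
$$
\mathcal E_j=\int\big(\mathfrak m\psi_{j+1}^2+q_j^2/\mathfrak a\big).
$$
Assume inductively that $\|\sqrt{\mathfrak m}\,\psi_i\|$ is flat for $i\le j$ and that $\|\sqrt{\mathfrak a}\,\partial_x\psi_i\|$ is flat for $i<j$. By (5.6), $\|\sqrt{\mathfrak a}\,\partial_x\psi_j\|\le\mathcal E_j^{1/2}+\flat$.

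Differentiate (5.3) $j$ times and test with $\psi_{j+1}$. The logarithmic $\tau$-derivatives of $\mathfrak m$ and $\mathfrak a$ are $O(1/\tau)$, so
$$
\tfrac12\mathcal E_j'=\int(\mathfrak m\psi_{j+2}-\beta_j)\psi_{j+1}+\int\frac{q_j}{\mathfrak a}\big(q_{j+1}-\mathfrak a\,\partial_x\psi_{j+1}\big)+O(\mathcal E_j/\tau).
$$
By (5.6) and (5.7), the right side is at most $C\mathcal E_j/\tau+\flat$. So $\mathcal E_j$ is flat, and the induction closes.

In particular $\int y^{8/5}(\partial_x\psi_j)^2$ is flat. Cauchy–Schwarz then gives
$$
|\psi_j|\le\flat\,x^{1/2}y^{-3/10}\qquad(0\le j\le2k-1). \tag{5.8}
$$

*Step 4: pointwise bounds.* Fix a cell with left endpoint $x_0$, and put $y_0=M-x_0$. Let $\hat\psi_j$ be the constant value of $y^{3/5}\partial_x\psi_j$ on it. Let $\varphi\in\mathbb V_n$ be zero to the left of the cell and rise to one across it, remaining one afterwards. Then $\varphi_x\,dx$ is a probability measure on the cell, and $\int y\,\varphi_x\asymp y_0$.

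Test the $j$-th derivative of (5.3) with $\varphi$. By (5.6) and (5.7), for $j\le2k-1$,
$$
|\hat\psi_j|\le C\tau^{-C}\Big(\sum_{i<j}|\hat\psi_i|+\frac1{y_0}\int_{x_0}^Mx^{-4/3}\sum_{i\le j+2}|\psi_i|\Big)+\flat. \tag{5.9}
$$
For $j=0$ the mean value theorem replaces (5.6).

Insert (5.8) and induct on $j$. This gives $|\hat\psi_j|\le\flat\,y_0^{-3/10}$ for $j\le2k-3$. For these $j$ we then have $|\partial_x\psi_j|\le\flat\,y^{-9/10}$, hence $|\psi_j|\le\flat\,x$.

A second use of (5.9) gives $|\hat\psi_j|\le\flat$ for $j\le2k-5$. So $\Sigma_{2k-5}$ is flat. ∎

### 5.2 The limit $n\to\infty$

As long as $\Sigma_6\le\tau$, Proposition 5.1 gives $\Sigma_7\le C\tau^2$ with $C$ independent of $n$. Choose $T\le T_0$ with $CT\le\frac12$. By continuity, every discrete solution exists on $(0,T]$ and satisfies $\Sigma_6\le\tau$ there. Since $2k-5>k$ for $k\ge6$, induction shows that every $\Sigma_k$ is flat on $(0,T]$, uniformly in $n$.

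By the Arzelà–Ascoli theorem, a subsequence $\psi^{(n)}$ converges uniformly, with all $\tau$-derivatives, to a function $\psi$. The limit satisfies $|\partial_x\psi_j|\le\flat\,\bar v$ for all $j$, and $|\psi_x|\le\bar v/2$.

Fix $\tau>0$. Then $\beta^{(n)}\to\beta$ in $L^1$, with majorant $Cx^{-1/3}$. Let $x\in(0,M)$ not be a grid point for any $n$, and use the test function of Step 4 for the cell containing $x$. The oscillation of $q^{(n)}$ on that cell tends to zero. Hence $q^{(n)}(x)\to-\int_x^M\beta$.

Since $P$ is strictly increasing, $\psi_x^{(n)}$ converges almost everywhere. By dominated convergence its limit is $\psi_x$. Therefore $V=\bar V+\psi$ satisfies
$$
\bar P-P(\rho)-\mathfrak r=-\int_x^M\big(B[V]-B[\bar V]\big).
$$
By the definition of $\mathfrak r$, this is (4.2).

### 5.3 Smoothness

We work locally in $\tau>0$, where $\rho\asymp y^{3/5}$. For a given space variable, let $\mathcal C^l$ be the class of functions with jointly continuous derivatives of every order in $\tau$ and of order at most $l$ in space.

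On $x>0$ use the variable $\xi=y^{1/5}$ and put $\varrho=\rho/\xi^3$. Then (4.2) and $V_x=1/\rho$ become
$$
4\int_0^{\varrho^{1/3}}\frac{s^4\,ds}{\sqrt{1+\xi^2s^2}}=5\int_0^1s^4B[V](\tau,s\xi)\,ds,\qquad V_\xi=-\frac{5\xi}\varrho .
$$
The left side of the first equation is smooth in $(\xi,\varrho)$ and has positive $\varrho$-derivative. So $V\in\mathcal C^l$ implies $\varrho\in\mathcal C^l$, and then $V\in\mathcal C^{l+1}$. Since $V\in\mathcal C^0$, both functions are smooth up to $\xi=0$. The second equation shows that $(R-r)/\xi^2$ is smooth and positive.

Near the centre use $\eta=x^{2/3}$ and put $\phi=r/x^{1/3}$. Then
$$
\frac{4\pi}3\phi^3=\int_0^1\frac{ds}{\rho(\tau,s^{2/3}\eta)},\qquad\partial_\eta P(\rho)=-\frac3{8\pi}\Big(\frac{\phi_{\tau\tau}}{\phi^2}+\frac1{\phi^4}\Big).
$$
Since $\partial_\tau^jB[V]=O(x^{-1/3})$, equation (4.2) gives $\rho\in\mathcal C^0$. The two identities show that $\rho\in\mathcal C^l$ implies $\phi\in\mathcal C^l$, and then $\rho\in\mathcal C^{l+1}$.

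So $r$ is a smooth solution of (1.1).

### 5.4 Asymptotics and energy

Write $r=\lambda z(1+\theta)$, where $1+\theta=e^{a+u}(1+\psi/\bar V)^{1/3}$. Then $\theta\in O^{1/2}$ and $b\theta\in S^{3/2}$. Moreover
$$
r_\tau=\lambda_\tau z\big(1+(D+1)\theta\big),\qquad r_{\tau\tau}=\lambda^{-2}z(-\gamma+\mathcal I\theta),\qquad P(\rho)=\bar P\,(1+\flat).
$$
This gives the three asymptotic formulas of Theorem 2. In particular $R\to0$.

Finally, $r_\tau^2+2rr_{\tau\tau}\in\lambda^{-1}z^2(b-2\gamma+S^{3/2})=z^2(\sigma+S^{1/2})$. Hence
$$
I''-2K=\int(r_\tau^2+2rr_{\tau\tau})\longrightarrow\sigma I_\gamma=2E .
$$
By (3.1), the energy of the solution is $E$. Returning to $t=-\tau$ completes the proof of Theorem 2, and hence of Theorem 1. ∎
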